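\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tg}{\mathbf{t}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\step}[1]{\medskip\noindent\underline{\emph{#1}}.}

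\title[Water waves with arbitrary vorticity]{Almost global existence for periodic gravity-capillary water waves with arbitrary vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the two-dimensional free boundary Euler equations with gravity and surface tension in a periodic layer of finite depth, with no structural assumption on the vorticity. For almost every surface tension and every $r$, we show that smooth data of size $\eps$ in a high Sobolev norm generate smooth solutions up to time $\eps^{-r}$, and that the energies of the low harmonics of the surface are almost conserved. Such a lifespan was known only for constant vorticity.
Since the vorticity may develop very small scales, we use only its supremum and measure regularity in time, along the particle paths. Energies built on material derivatives are shown to grow at most polynomially. A normal form performed on the trajectories shows that the action of the fast waves remains extremely small. The result follows by interpolation between these two bounds.
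\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An ideal fluid fills the layer $\Omega_t=\{(x,y)\in\T\times\R:\ -h<y<\eta(t,x)\}$, $\T=\R/2\pi\Z$, whose upper boundary $\Gamma_t$ is free. Its velocity $u=(u^1,u^2)$ and its pressure $P$ satisfy
\begin{equation}\tag{WW}\label{ww}
\left\{\begin{array}{ll}
\partial_tu+u\cdot\nabla u=-\nabla P-ge_2,\quad \dv u=0&\text{in }\Omega_t,\\[.5ex]
\partial_t\eta=u^2-u^1\partial_x\eta,\quad P=-\sigma\kappa&\text{on }\Gamma_t,\\[.5ex]
u^2=0&\text{on }\{y=-h\}.
\end{array}\right.
\end{equation}
Here $\kappa=\partial_x^2\eta\,(1+(\partial_x\eta)^2)^{-3/2}$, and the gravity $g$, the depth $h$ and the surface tension $\sigma$ are positive. The vorticity $\omega=\curl u$ is transported by the flow. By a \emph{datum} we mean a $C^\infty$ pair $(\eta_0,u_0)$ such that $\int\eta_0=0$ and $u_0$ is divergence free and tangent to the bottom. We ask for how long a datum of size $\eps$ produces a smooth solution. The time scale of the local theory is $\eps^{-1}$.

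Much more is known when $\omega$ is constant, because \eqref{ww} then reduces to a Hamiltonian system on the surface. Berti and Delort \cite{BD18} reached all polynomial times for even irrotational waves, and Berti, Maspero and Murgante proved the following.

\begin{theorem}[\cite{BMM24}]
Fix a constant vorticity. For almost every $\sigma$, every $r$ and every large $s$, perturbations of the flat shear flow which have this vorticity and have small size $\eps$ in $H^s$ exist and remain $O(\eps)$ in $H^s$ for $|t|\le\eps^{-r}$.
\end{theorem}

The proof is a Birkhoff normal form. It rests on the fact that, for almost every $\sigma$, the linear frequencies
\begin{equation}\label{freq}
\lambda_n=\sqrt{n\tanh(hn)\,(g+\sigma n^2)},\qquad n\ge1,
\end{equation}
are non resonant (see Definition \ref{defNR}). Without surface tension, the lifespan $\eps^{-2}$ for constant vorticity is due to Ifrim and Tataru \cite{IT19}.

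For general vorticity there are few long time results. Ginsberg and Pusateri \cite{GP24} continue localized three-dimensional gravity waves almost up to the inverse size of the vorticity. Longer times have been obtained for a pair of point vortices moving away from the surface \cite{Su20,SSW26}. We know of no result for \eqref{ww} which gains a power of $\eps$ over the local time for general small data.

There is a real obstruction. Hu, Luo and Yao \cite{HLY24} for periodic capillary waves, and Tu \cite{Tu26} for gravity-capillary waves on the line, constructed data of size $\eps$ for which $\|\nabla\omega\|_{L^\infty}\ge\eps\exp(ce^{c\eps t})$ as long as the solution exists. So one cannot expect high Sobolev norms to remain small, as the normal forms above require. After a time slightly longer than $\eps^{-1}$, the surface is coupled to a flow about which we know only that its vorticity is bounded. We prove that no singularity appears in spite of this.

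\begin{theorem}\label{thmWW}
Let $g,h>0$. For almost every $\sigma>0$ and every $r\ge1$ there exist $s$, $C$ and $\eps_0>0$ with the following property. If $\eps<\eps_0$ and a datum satisfies $\|\eta_0\|_{H^s}+\|u_0\|_{H^s}\le\eps$, then the solution of \eqref{ww} exists and is smooth for $|t|\le\eps^{-r}$, and on this interval
\begin{equation}\label{bound}
\|\eta(t)\|_{C^3}+\sup_{2\le p<\infty}p^{-1}\|u(t)\|_{W^{1,p}(\Omega_t)}\le C\eps .
\end{equation}
\end{theorem}

No symmetry is assumed, and the vorticity need not vanish near the surface. The more precise Theorem \ref{main} adds that the low harmonics of the surface exchange almost no energy, either with each other or with the vortical flow.

The proof separates waves from vortices by their frequency \emph{in time}, measured along the particle paths $X(t)$. In a fixed domain these paths are smooth even when the vorticity is merely bounded \cite{Gam94,Sue11}. We therefore work with energies built on material derivatives, as is common for free boundaries \cite{CL00,CS07}. The rough velocity field produces error terms of top order. In Section \ref{secE} we cancel them by a virial identity, using the arclength frame of \cite{HLS94,Amb03}. What remains is sublinear in the energy, which then grows at most polynomially. Modified energies with time derivatives were used for the same purpose in \cite{PTV17} for Schr\"odinger equations.

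A polynomial bound is useful only in combination with a quantity which stays extremely small. Here we use a technique of Bernier, Faou and Gr\'ebert \cite{BFG20} for semilinear wave equations (see also \cite{BBGI25}). One cuts the modes at $N=\eps^{-\delta}$, shows by a weak non resonance condition that a single quadratic quantity of the high modes is almost conserved, and makes this quantity small initially by taking smooth data. In our setting no change of variables in phase space is made. In Section \ref{secNF} we extract from $X(t)$, by a Fourier multiplier in time, a part $X_+$ which consists of the fast waves and their side bands. This multiplier almost obeys the chain rule. Hence $X_+$ almost solves the linearized equations, and
$$\Ac=\operatorname{Im}\int\overline{X_+}\cdot\partial_tX_+$$
is almost conserved. This quantity is a version of the wave action of Andrews and McIntyre \cite{AM78}. Obtaining almost invariants from an expansion of the trajectory is also the principle of modulated Fourier expansions \cite{CHL08}.

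\section{Setting and statement}

All solutions are smooth, and constants may depend on $g,h,\sigma$. For non integer $a$, $C^a$ is the H\"older--Zygmund space. We recall that $\int\eta$, $\|\omega\|_{L^\infty}$ and the energy $\frac12\int|u|^2+\frac g2\int\eta^2+\sigma(L-2\pi)$ are conserved, where $L$ is the length of $\Gamma_t$.

\subsection{Material derivatives}

Let $D=\partial_t+u\cdot\nabla$, and write $f_j=D^jf$. Let $X=(x,y)$ and $v_j=D^jX$. Thus $v_1=u$, and $v_j$ is tangent to the bottom for $j\geq1$. We set $q=P+gy$ and $(a,b)^\perp=(-b,a)$.

On $\Gamma=\Gamma_t$, let $\ell$ be the arclength and $f'=\partial_\ell f$. The tangent is $\tg=(\cos\theta,\sin\theta)$, the outer normal is $\nn=\tg^\perp$, and $\kappa=\theta'$. We define $m_j$ by $D^j(d\ell)=m_j\,d\ell$. Our basic norms are
$$M_k=\|\omega\|_{L^\infty}+\sum_{j=1}^k\|v_j\|_{L^2(\Omega)},\qquad W_k=M_{k+1}+\|\theta_k\|_{L^2(\Gamma)}.$$

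For two vector fields, define a symmetric bracket and a trilinear form by
$$\{\phi,\psi\}\,dx\wedge dy=d\phi^1\wedge d\psi^2+d\psi^1\wedge d\phi^2,\qquad B(f,\phi,\psi)=\int_\Omega f\{\phi,\psi\}.$$
Then $\{X,\phi\}=\dv\phi$. The operator $D$ commutes with $d$ and preserves area, so both objects obey the Leibniz rule. Since $\{\phi,\psi\}=\dv(\phi\dv\psi-\phi\cdot\nabla\psi)$, for fields tangent to the bottom we have
\begin{equation}\label{ibp}
B(f,\phi,\psi)=-\int_\Omega\nabla f\cdot(\phi\dv\psi-\phi\cdot\nabla\psi)+\int_\Gamma f\,\phi\cdot(\psi')^\perp .
\end{equation}

We differentiate the relations $\{X,X\}=2$, $\sum_ldu^l\wedge dX^l=\omega\,dx\wedge dy$, $dq=-v_2\cdot dX$, $dX=\tg\,d\ell$ and $d\theta=\kappa\,d\ell$. This gives
\begin{gather}
\dv v_j=-\frac12\sum_{0<i<j}\binom ji\{v_i,v_{j-i}\},\label{div}\\
\curl v_j\,dx\wedge dy=-\sum_{0<i<j}\binom{j-1}i\sum_l dv^l_{j-i}\wedge dv^l_i\qquad(j\ge2),\label{curl}\\
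dq_j=-\sum_{i=0}^j\binom ji v_{j+2-i}\cdot dv_i,\label{dq}\\
v_j'=\sum_{i=0}^j\binom ji\tg_i\,m_{j-i},\qquad\theta_j'=\sum_{i=0}^j\binom ji\kappa_i\,m_{j-i},\qquad P_j=-\sigma\kappa_j\quad\text{on }\Gamma.\label{bdy}
\end{gather}
Writing $\tg=e^{i\theta}$, one sees that for $j\ge1$
\begin{equation}\label{bell}
\begin{array}{l}
\tg\cdot\tg_j\ \text{ is a polynomial in }\theta_1,\dots,\theta_{j-1}\text{ of order at least }2,\\
\nn\cdot\tg_j-\theta_j\ \text{ is a polynomial in }\theta_1,\dots,\theta_{j-2}\text{ of order at least }3.
\end{array}
\end{equation}
Finally, as $\sigma\tg'=-P\nn$, every field $\phi$ tangent to the bottom satisfies
\begin{equation}\label{weak}
\int_\Omega(v_2+ge_2)\cdot\phi+\sigma\int_\Gamma\tg\cdot d\phi=B(P,X,\phi).
\end{equation}

We shall also use the parameter $z=2\pi\ell/L\in\T$, where $\ell$ is counted from a marked particle. Let
$$\gamma=\dot L/L,\qquad\beta=\int_0^\ell(m_1-\gamma)\,d\ell .$$
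Then $D=\partial_t+\beta\partial_\ell$ on $\Gamma$, the time derivative being taken at fixed $z$.

\subsection{Local solutions}

We take as known the local existence theorem \cite{CS07,SZ11}, in the following form\footnote{For a layer with a flat bottom see \cite[Section 1.2]{LZ23}, and \cite{LZ22} where gravity is included.}. For $s\in3\mathbb N$, $s\geq s_0$, data in $H^{s+1}\times H^s$ with $\eta_0\ge-h/2$ generate a unique solution, continuous with values in this space, on a time interval which depends only on their norm. We need its usual complement.

\begin{lemma}\label{persist}
A solution with smooth datum remains smooth as long as it is bounded in $H^{s_0+1}\times H^{s_0}$ and $\eta\ge-h/2$.
\end{lemma}

\begin{proof}
Let $\mathsf S=1+\|\eta\|_{H^{s+1}}+\|u\|_{H^s}$, $u_\nn=u\cdot\nn$ and $u_\tg=u\cdot\tg$. Split $q$ into a harmonic function and a function vanishing on $\Gamma$, both with Neumann condition at the bottom. The second one is $O(\mathsf S)$ in $H^{s+1}$ by tame elliptic estimates. For the first one use Cauchy's formula: in arclength, the Cauchy kernel differs from that of the Hilbert transform by a kernel which is $O(\mathsf S)$ in $H^{s-1/2}(\T^2)$. Thus $\partial_\nn q=|\partial_\ell|q+O(\mathsf S)$ in $H^{s-1/2}$. The identities $D\theta=u_\nn'+\kappa u_\tg$ and $Du_\nn=-\partial_\nn q-u_\tg D\theta$ become
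$$\partial_t\theta+(\beta-u_\tg)\theta'=u_\nn',\qquad\partial_tu_\nn+(\beta+u_\tg)u_\nn'=(\sigma|\partial_\ell|-u_\tg^2)\theta'+O_{H^{s-1/2}}(\mathsf S),$$
where $(\beta-u_\tg)'=-\kappa u_\nn-\gamma\in H^{s-1}$. By the Kato--Ponce commutator estimate, applied after mollification, the time derivative of
$$\int_\Gamma\Big(\big(|\partial_\ell|^{s-\frac12}u_\nn\big)^2+\sigma\big(|\partial_\ell|^s\theta\big)^2-u_\tg^2\big(|\partial_\ell|^{s-\frac12}\theta\big)^2\Big)+\|\omega\|_{H^{s-1}}^2$$
is $O(\mathsf S^2)$. This quantity controls $\mathsf S^2$ up to an additive constant, so Gronwall's lemma bounds $\mathsf S$ for every $s$.
\end{proof}

\subsection{Lagrangian formalism}\label{secLag}

Fix a time $t_0$. We label the particles by the flat layer $S=\T\times(-h,0)$, through the area preserving map
$$X(t_0,a)=\big(x(a_1),\,a_2+(1+a_2/h)\,\eta(t_0,x(a_1))\big),\qquad(1+\eta/h)\,dx=da_1,\quad x(0)=0.$$
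Write $X(t,a)=a+\xi(t,a)$ and $\alpha=\partial_t^2\xi$. We regard $q$ and $w=\sin\theta$ as functions of the labels, $w$ being defined on the top $\{a_2=0\}$, and we set $Z=(\xi,q,w,\alpha)$. Define
$$\mathcal L(\xi,q,w)=\Big(\nabla q,\ \dv\xi,\ \curl\xi,\ \partial_1\xi^2-w,\ \sigma\partial_1w+q-g\xi^2,\ \int_S\xi^1\Big),$$
where the fourth and fifth entries are taken on the top. On $\Gamma$ we have $dy=\tan\theta\,dx$ and $dw=\kappa\,dx$. Using also the conservation of horizontal momentum, we obtain from \eqref{ww} the system\footnote{The interior equations are those of Cauchy, which are used in \cite{ZF14} to study the regularity of the paths.}
\begin{equation}\label{flat}
\mathcal L(\xi,q,w)=(-\alpha+\Nc_1,\Nc_2,c,\Nc_4,\Nc_5,c_0),\qquad\partial_tc=\omega+\Nc_3,\qquad\partial_t^2c_0=0.
\end{equation}
Here $\omega$ does not depend on $t$, and
\begin{gather*}
\Nc_1=-(\nabla\xi)^T\alpha,\qquad\Nc_2=-\det\nabla\xi,\qquad\Nc_3=\sum_l(\partial_2\dot\xi^l\partial_1\xi^l-\partial_1\dot\xi^l\partial_2\xi^l),\\
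\Nc_4=\frac{w\,(1+\partial_1\xi^1)}{\sqrt{1-w^2}}-w,\qquad\Nc_5=-(q-g\xi^2)\,\partial_1\xi^1.
\end{gather*}
For $20\le p<\infty$ we measure $Z$ and $\Nc$ in the spaces
\begin{align*}
Y_p&=\{\xi\in W^{1,p}(S):\ \xi^2|_{a_2=-h}=0\}\times W^{1,3/2}(S)\times H^{3/4}(\T)\times L^2(S),\\
\tilde Y_p&=L^{3/2}(S)\times L^p(S)\times L^p(S)\times W^{-1/p,p}(\T)\times H^{-1/4}(\T).
\end{align*}
On the top, $q\in H^{1/6}$, $w\in C^{1/4}$ and $\partial_1\xi\in W^{-1/p,p}\subset C^{-1/10}$. The usual product rules then show that $\Nc$ is a convergent series of bounded multilinear maps from $Y_{2p}$ to $\tilde Y_p$, of degree at least two. Only $\Nc_3$ involves a time derivative.

Let $\varphi_n=e^{ina_1}\cosh(n(a_2+h))/\cosh(nh)$, and let $Q_n$ be the orthogonal projection of $L^2(S)$ onto the span of $\nabla\varphi_n$ and $\nabla\varphi_{-n}$.

\begin{lemma}\label{inverse}
The operator $\mathcal L$ has a left inverse $\Rc$, independent of $p$, which is bounded from $\tilde Y_p\times\R$ to $W^{1,p}\times W^{1,3/2}\times H^{3/4}$. The first component of $\Rc(\alpha,0,\dots,0)$ is $K\alpha$, where $K=\sum_{n\ge1}\lambda_n^{-2}Q_n$. The first component of $\Rc(0,0,c,0,0,c_0)$ is annihilated by every $Q_n$.
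\end{lemma}

\begin{proof}
Given $(f_1,\dots,f_6)$, let $\nabla q$ be the gradient part in the Helmholtz decomposition of $f_1$. Let $\zeta$ denote $\xi^2$ on the top. The nonzero Fourier modes of $\zeta\in W^{1-1/p,p}$ and $w\in H^{3/4}$ are determined by
$$(\sigma\partial_1^2-g)\zeta=f_5-q+\sigma\partial_1f_4,\qquad\sigma\partial_1w=f_5-q+g\zeta .$$
The means of $\zeta$, $w$ and $q$ on the top are found by integrating the second, fourth and fifth equations. Then $\xi\in W^{1,p}$ is determined by its divergence, its curl, its normal trace and $\int\xi^1$.

For the data $(\alpha,0,\dots,0)$, the field $\xi$ is a harmonic gradient and $\hat\zeta(n)=\hat q(n)/(g+\sigma n^2)$. Moreover $\|\nabla\varphi_n\|^2=2\pi n\tanh(hn)$ and $\langle\alpha,\nabla\varphi_n\rangle=\hat q(n)\|\nabla\varphi_n\|^2$. This gives $K$. For the data $(0,0,c,0,0,c_0)$, the field $\xi$ is divergence free and tangent to $\partial S$.
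\end{proof}

\begin{lemma}\label{ell}
Let $j\ge1$ and $20\le p<\infty$. If $\|\eta\|_{C^3}+M_4$ is small enough, depending on $j$ and $p$, then
\begin{equation}\label{ell1}
\|v_j\|_{W^{1,p}}+\|q_j\|_{W^{1,3/2}}+\|\theta_j\|_{H^{3/4}}+\|m_j\|_{C^{-1/10}}\le C(1+M_{j+1})^CM_{j+2}.
\end{equation}
If $\|\eta\|_{C^3}+M_4$ is below a fixed constant, then for all $p\ge2$, with $C$ independent of $p$,
\begin{gather}
\|\eta\|_{C^{7/2}}+\|\partial_t\eta\|_{C^{3/2}}\le CM_4,\label{ell2}\\
\|u\|_{W^{1,p}}\le Cp\,(M_1+\|\partial_t\eta\|_{C^{5/4}}).\label{ell3}
\end{gather}
\end{lemma}

\begin{proof}
Differentiate \eqref{flat} $j$ times at $t=t_0$ and apply $\Rc$. At that time $\xi$ is small in $C^3$, $w$ and $q|_{a_2=0}$ are small in $C^1$, and $\alpha$ is small in $L^2$. So the nonlinear terms containing $\partial_t^j(\xi,q,w)$ are absorbed by the left-hand side. We have $\|\partial_t^i\alpha\|_{L^2}\le M_{i+2}$, and the remaining terms are estimated by induction on $j$, with $2p$ in place of $p$. The bound on $m_j$ follows from \eqref{bdy}. This proves \eqref{ell1}.

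The function $q|_\Gamma=g\eta-\sigma\kappa$ has zero mean in $x$, and $q'=-v_2\cdot\tg$. Hence it is $O(M_4)$ in $C^{3/2}$. Testing against $\eta$ bounds $\|\eta\|_{H^1}$, and the equation then bounds $\|\eta\|_{C^{7/2}}$. The bound on $\partial_t\eta=u_\nn/\cos\theta$ follows from $u_\nn'=\theta_1-\kappa u_\tg$ and $\theta_1'=\kappa_1+\kappa m_1$.

For \eqref{ell3}, split the stream function into a harmonic part and a part vanishing on $\partial\Omega$. Apply Schauder's estimate to the first one, and to the second one the $W^{2,p}$ estimate, whose constant is $O(p)$ \cite{Yud63}.
\end{proof}

\subsection{Non resonance condition}

\begin{definition}\label{defNR}
The frequencies \eqref{freq} are \textbf{non resonant} if for every $d\ge1$ there exist $\nu(d)>0$ and $C_d>0$ such that, for all $N\geq1$ and all $c\in\Z^N$ with $0<\sum|c_n|\le d$,
$$|c_1\lambda_1+\dots+c_N\lambda_N|\ge C_d^{-1}N^{-\nu(d)}.$$
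\end{definition}

The next fact is known \cite{BD18,BMM24}. We recall its short proof.

\begin{proposition}\label{NR}
For almost every $\sigma>0$ the frequencies are non resonant.
\end{proposition}

\begin{proof}
Let $\sigma$ range over a compact interval and let $f=\sum c_n\lambda_n$. The derivative $\partial_\sigma^j\lambda_n$ is $\lambda_nx_n^j$ times a nonzero number depending only on $j$, where $x_n=n^2/(g+\sigma n^2)$. The $x_n$, $n\le N$, are bounded and separated by $C^{-1}N^{-3}$. Vandermonde's formula gives $\max_{j<d}|\partial_\sigma^jf|\ge C^{-1}N^{-3d^2}$, while $\|f\|_{C^d}\le CN^{3/2}$. Cut the interval into $CN^C$ pieces, on each of which one of these derivatives keeps half of this lower bound. It follows that $\{|f|\le\epsilon\}$ has measure at most $CN^C\epsilon^{1/d}$. There are at most $(2N+1)^d$ vectors $c$, and the Borel--Cantelli lemma concludes.
\end{proof}

\subsection{Statement}

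The linear energy of the $n$-th harmonic of the surface is proportional to
$$I_n(t)=|\partial_t\hat\eta(t,n)|^2+\lambda_n^2|\hat\eta(t,n)|^2 .$$

\begin{theorem}\label{main}
Assume that the frequencies are non resonant, and let $r\ge1$ be an integer. There exist $s$, $C$, $\delta>0$ and $\eps_0>0$ such that, for $\eps<\eps_0$, every datum with $\|\eta_0\|_{H^s}+\|u_0\|_{H^s}\le\eps$ generates a smooth solution on $[-\eps^{-r},\eps^{-r}]$. This solution satisfies \eqref{bound} and
\begin{equation}\label{actions}
|I_n(t)-I_n(0)|\le\eps^{5/2}\qquad\text{for }1\le n\le\eps^{-\delta},\quad|t|\le\eps^{-r}.
\end{equation}
\end{theorem}

By Proposition \ref{NR}, this implies Theorem \ref{thmWW}.

\section{Polynomial growth of the energies}\label{secE}

This section does not use the non resonance condition. We set
$$E_k=\frac12\int_\Omega|v_{k+1}|^2+\frac12\int_\Gamma(\sigma\theta_k^2+gy_k^2).$$

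\begin{proposition}\label{energy}
Let $k\ge20$. There exist $c,C>0$ such that, as long as $\|\eta\|_{C^3}+M_4\le c$,
$$\frac{d}{dt}\big(L^{3k+\frac32}E_k+R_1\big)=R_2,\qquad|R_1|+|R_2|\le C(1+M_k)^CM_k^{1+c}\,W_k^{2-c}.$$
\end{proposition}

Until the end of its proof we write $M=M_k$, $W=W_k$ and $v=v_{k+1}$, and the constants in $\lesssim$ and $O(\cdot)$ are polynomial in $M$. The letter $G$ stands for $M^cW^{1-c}$, where $c>0$ may decrease from line to line. Thus $M\le G\le W$.

\begin{lemma}\label{levels}
Apart from $v_0$, $m_0$ and $P_0$, we have:
\begin{itemize}
\item[(i)] $\|v_j\|_{W^{1,20}}+\|q_j\|_{W^{1,20}}+\|\theta_j\|_{H^{3/4}}+\|m_j\|_{C^{-1/10}}\lesssim M$ for $j\le k-4$.
\item[(ii)] $\|v_j\|_{W^{1,6}}+\|\theta_j\|_{H^{2/3}}+\|\kappa_j\|_{H^{9/20}}\lesssim G$ and $\|P_j\|_{H^1}\lesssim W$ for $j\le k-1$.
\item[(iii)] $\|v_j\|_{W^{1,3}}+\|m_j\|_{H^{-2/5}}\lesssim G$ for $j\le k$.
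\item[(iv)] $\dv v_k$, $D\dv v_k$ and $\dv v$ are $O(MG)$ in $L^2$, and
$$\|v+\nabla P_{k-1}\|_{L^2}\lesssim G,\qquad\|v_{k+2}+\nabla P_k\|_{L^{3/2}}\lesssim W,\qquad\int_\Omega(\eta-y)|v|^2\lesssim G^2.$$
\end{itemize}
\end{lemma}

\begin{proof}
The norms in \eqref{ell1} are $O(M)$ for $j\le k-2$ and $O(W)$ for $j=k-1$. With \eqref{dq} this gives (i).

Interpolation between $L^2$ and $W^{1,40}$ gives $\|v_{k-1}\|_{C^{9/10}}\lesssim G$. By \eqref{bdy}, $m_{k-1}$ and $\theta_{k-1}$ are then $O(G)$ in $C^{-1/10}$. Interpolating again, $\theta_{k-1}$ is $O(G)$ in $H^{2/3}\subset C^{1/6}$. Hence
\begin{equation}\label{vk}
v_k'=m_k\tg+\theta_k\nn+O(G)\quad\text{in }C^{-1/10}.
\end{equation}
We use \eqref{div} and \eqref{curl} in the standard estimate
$$\|\phi\|_{W^{1,p}}\lesssim\|\dv\phi\|_{L^p}+\|\curl\phi\|_{L^p}+\|\nn\cdot\phi'\|_{W^{-1/p,p}}+\|\phi\|_{L^2}.$$
It yields $\|v_{k-1}\|_{W^{1,6}}\lesssim G$, and then $\|v_k\|_{W^{1,3}}\lesssim G+\|\theta_k\|_{H^{-1/6}}\lesssim W$. Since $\|v_k\|_{L^2(\Omega)}\le M$, the trace inequality gives $\|v_k\|_{L^2(\Gamma)}\lesssim G$. By \eqref{vk}, $\theta_k$ is $O(G)$ in $H^{-1}$, hence in $H^{-1/6}$ by interpolation. Therefore $\|v_k\|_{W^{1,3}}\lesssim G$. Traces of $W^{1,3}$ belong to $H^{3/5}$, so (iii) follows.

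H\"older's inequality in \eqref{div} and \eqref{dq} now gives the bounds on $P_j$, the bounds on $\kappa_j$ for $j\le k-2$, and (iv) except for its last estimate. By \eqref{bdy}, $\kappa_{k-1}$ is $O(G)$ in $H^{-2/5}$. It is $O(W)$ in $H^{1/2}$, which completes (ii).

Finally let $\varphi$ be harmonic, equal to $P_{k-1}$ on $\Gamma$, with Neumann condition at the bottom, and let $\psi=P_{k-1}-\varphi$. Then
$$\|\nabla\psi\|_{L^2}^2=\int\nabla P_{k-1}\cdot\nabla\psi=\int\psi\dv v+O(G\|\nabla\psi\|_{L^2}),$$
so that $\|v+\nabla\varphi\|_{L^2}\lesssim G$. We conclude with the square function estimate $\int(\eta-y)|\nabla\varphi|^2\lesssim\|\varphi\|^2_{L^2(\Gamma)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{energy}]
Call a function of time \emph{good} if it is $O(MGW)$. Write $F\equiv\tilde F$ if $F-\tilde F$ is the sum of a good function and the derivative of a good function. This relation is preserved by multiplication by $\gamma$ or by a power of $L$. So it suffices to prove
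\begin{equation}\label{goal}
\dot E_k\equiv-\tfrac32(2k+1)\gamma E_k .
\end{equation}

\step{Lower order terms}
In the bulk, Lemma \ref{levels} gives the following rule, because one of the three indices is at most $k-4$.
\begin{itemize}
\item[(R0)] $B(P_i,v_j,v_l)$ is good if $1\le i\le k-1$, $1\le j,l\le k$ and $i+j+l\le2k+1$.
\end{itemize}
On $\Gamma$ we call \emph{admissible} the functions $y$, $\theta_j$ and $\kappa_j$ ($j\le k-1$), $v_j$ ($1\le j\le k$), $\beta_j$ and $\gamma_j$ ($j\le2$), and the \emph{densities} $m_j$ and $v_j'$ ($1\le j\le k$). Consider an integral $\int_\Gamma F(\theta)f^1\cdots f^n$, with $F$ smooth, $n\ge3$, at most one density, and sum of the indices at most $2k+2$.
\begin{itemize}
\item[(R1)] It is good if all the factors are admissible. It is also good if one factor is $\theta_k$ and the others are admissible functions.
\item[(R2)] It is $\equiv0$ if one index exceeds the admissible range by one, while the other factors remain admissible when their index is raised by one.
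\end{itemize}
Indeed, at most two indices exceed $k-4$. Functions of lower index are $O(M)$ in $H^{3/4}$, and they multiply $H^{2/5}$. All admissible functions are $O(G)$ in $H^{9/20}$, and $H^{9/20}\cdot H^{9/20}\subset H^{2/5}$. Densities are $O(G)$ in $H^{-2/5}$, and $O(M)$ if their index is at most $k-4$. This proves (R1), and (R2) follows by one integration by parts in time.

One term escapes these rules. We claim that
\begin{equation}\label{border}
\int_\Gamma\beta\,m_1\,\kappa_{k-1}\,\theta_k\equiv0 .
\end{equation}
In the variable $z$ this is $\int\theta_kf\mu\,dz$, with $f=\kappa_{k-1}$ and $\mu=L\beta m_1/2\pi$. We have $\|\mu\|_{C^{-1/10}}\lesssim M$. Since $D(\mu\,dz)=(\beta_1m_1+\beta m_2)\,d\ell$, we also have $\|\partial_t\mu\|_{C^{-11/10}}\lesssim M$. From \eqref{bdy} and $\kappa_k=\partial_tf+\beta f'$ we get
$$\partial_z\theta_k=\frac L{2\pi}\partial_tf+O(W)\quad\text{in }H^{-1/2},$$
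and in particular $\|\partial_tf\|_{H^{-1}}\lesssim W$. With the usual Littlewood--Paley notation, let $\rho=\sum_{j\ge3}S_{j-3}f\,\Delta_j\mu$. It has zero mean, and
$$\|f\mu-\rho\|_{L^2}+\|\rho\|_{H^{-1/4}}\lesssim M\|f\|_{H^{1/4}}\lesssim MG,\qquad\|\partial_t\rho\|_{H^{-5/4}}\lesssim MW.$$
Consequently
$$\int\theta_kf\mu\equiv\int\theta_k\rho\equiv-\frac L{2\pi}\int\partial_tf\,\partial_z^{-1}\rho\equiv\frac L{2\pi}\int f\,\partial_z^{-1}\partial_t\rho .$$
The last integral is good, which proves \eqref{border}.

\step{The energy identity}
Differentiating \eqref{weak} with $D\phi=0$, we get, at each time and for every $\phi$ tangent to the bottom,
\begin{equation}\label{weakk}
\int_\Omega v_{k+2}\cdot\phi+\sigma\int_\Gamma\tg_k\cdot\phi'=\sum_{j=0}^k\binom kjB(P_{k-j},v_j,\phi).
\end{equation}
Take $\phi=v$. On the right we integrate by parts once in time and use (R0). By \eqref{div}, the term $j=0$ is $\equiv-(k+1)B(P_k,u,v_k)$. The term $j=1$ is $\equiv-kB(P_k,u,v_k)$, and the terms $2\le j\le k-1$ are $\equiv0$. By $P=q-gy$ and \eqref{ibp}, the term $j=k$ is
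$$\equiv\frac12\frac d{dt}B(P,v_k,v_k)\equiv-\frac g2\frac d{dt}B(y,v_k,v_k)\equiv-\frac g2\frac d{dt}\int_\Gamma y_k^2 .$$

On the left, put $[i,j,l]=\int_\Gamma\tg_i\cdot\tg_j\,m_l$. By \eqref{bdy},
$$\int_\Gamma\tg_k\cdot v'=\sum_{l=0}^{k+1}\binom{k+1}l[k,k+1-l,l].$$
The terms $l=0,1$ add up to $\frac12\frac d{dt}[k,k,0]+(k+\frac12)[k,k,1]$. For $l=2$ we have
$$2[k,k-1,2]=\frac d{dt}[k-1,k-1,2]-[k-1,k-1,3]\equiv0 .$$
The terms $3\le l\le k-1$ are $\equiv0$ by (R2), and the term $l=k$ is $(k+1)[k,1,k]$. Since $|\tg|=1$, the term $l=k+1$ is
$$-\frac12\sum_{0<j<k}\binom kj[j,k-j,k+1]\equiv k\,[k,1,k].$$
In the surviving terms we may replace $\tg_k$ by $\theta_k\nn$, thanks to \eqref{bell}, (R1) and (R2). We obtain
\begin{equation}\label{En}
\dot E_k\equiv-(2k+1)\Big(B(P_k,u,v_k)+\frac\sigma2\int_\Gamma m_1\theta_k^2+\sigma\int_\Gamma\theta_1\theta_km_k\Big).
\end{equation}

\step{A regular frame}
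Let $\varpi=\theta_1-\beta\kappa$. On $\Gamma$ we have
$$(u-\beta\tg)'=\gamma\tg+\varpi\nn,\qquad\varpi'=\kappa_1+\gamma\kappa-\beta\kappa'.$$
Thus $\varpi$, $\varpi'$ and $D\varpi$ are $O(M)$ in $L^\infty$. Regarding functions on $\Gamma$ as functions of $x$, define
$$U=\chi_0(y)\big((u-\beta\tg)|_\Gamma+(y-\eta)(-\varpi,\gamma)\big),\qquad V=u-U,$$
where $\chi_0$ is a smooth cutoff equal to $1$ for $y\ge-h/3$ and to $0$ for $y\le-2h/3$. By direct differentiation, $\|U\|_{W^{1,\infty}}+\|DU\|_{L^\infty}\lesssim M$ and
\begin{equation}\label{conf}
|\phi\cdot\nabla U-\gamma\phi-\varpi\phi^\perp|\lesssim M(\eta-y)|\phi|\qquad\text{for }\phi\in\R^2 .
\end{equation}
The field $V$ is tangent to $\partial\Omega$ and equals $\beta\tg$ on $\Gamma$. The commutator $[D,V\cdot\nabla]=(DV-V\cdot\nabla u)\cdot\nabla$ has coefficients $O(M)$ in $L^{20}$.

\step{The virial identity}
The function $\int v\cdot(V\cdot\nabla v_k)$ is good. We differentiate it and use Lemma \ref{levels}(iv), then \eqref{ibp}:
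\begin{align*}
0&\equiv\frac12\int|v|^2\dv U-\int\nabla P_k\cdot(V\cdot\nabla v_k)\\
&=\frac12\int|v|^2\dv U-B(P_k,V,v_k)-\int(V\cdot\nabla P_k)\dv v_k+\sigma\int_\Gamma\beta\kappa_k\,\nn\cdot v_k'.
\end{align*}
The third term is $\equiv\int(V\cdot\nabla P_{k-1})D\dv v_k\equiv0$. For the last one, \eqref{bdy}, \eqref{bell}, (R2) and \eqref{border} give
\begin{align*}
\int_\Gamma\beta\kappa_k\,\nn\cdot v_k'&\equiv\int_\Gamma\beta\kappa_k(\theta_k+k\theta_{k-1}m_1)\\
&\equiv\int_\Gamma\beta\theta_k(\theta_k'-\kappa m_k-2k\kappa_{k-1}m_1)\equiv-\frac12\int_\Gamma\beta'\theta_k^2-\int_\Gamma\beta\kappa\theta_km_k .
\end{align*}
We add the resulting identity to the bracket in \eqref{En}. As $m_1-\beta'=\gamma$, we find
\begin{equation}\label{En2}
\frac{-\dot E_k}{2k+1}\equiv B(P_k,U,v_k)+\frac12\int|v|^2\dv U+\frac{\sigma\gamma}2\int_\Gamma\theta_k^2+\sigma\int_\Gamma\varpi\theta_km_k .
\end{equation}

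\step{The remaining terms}
The term $B(P_{k-1},DU,v_k)$ is good, by \eqref{ibp} and (R1). Hence $B(P_k,U,v_k)\equiv-B(P_{k-1},v,U)$. By \eqref{ibp} and Lemma \ref{levels}(iv), the sum of the first two terms in \eqref{En2} is
$$\equiv\int\Big(v\cdot(v\cdot\nabla U)-\frac12|v|^2\dv U\Big)-\gamma\int_\Gamma P_{k-1}\,v\cdot\nn+\int_\Gamma\varpi P_{k-1}\,v\cdot\tg .$$
The first integral is $O(M\int(\eta-y)|v|^2)$ by \eqref{conf}, so it is good. By the divergence theorem the second term is $\equiv\gamma\int|v|^2$.

The third term cancels the last term of \eqref{En2}. Indeed, by \eqref{bdy}, \eqref{bell}, (R1) and (R2), we may replace $m_k$ there by $\tg\cdot v_k'$. We integrate by parts in $\ell$, using that $(\varpi\tg)'=O(M)$ in $L^\infty$, and then in time:
$$\sigma\int_\Gamma\varpi\theta_km_k\equiv-\sigma\int_\Gamma\varpi\,\theta_k'\,v_k\cdot\tg\equiv-\sigma\int_\Gamma\varpi\,\kappa_k\,v_k\cdot\tg\equiv-\int_\Gamma\varpi P_{k-1}\,v\cdot\tg .$$
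We have shown that
$$\dot E_k\equiv-(2k+1)\,\gamma\Big(\int|v|^2+\frac\sigma2\int_\Gamma\theta_k^2\Big).$$

Finally, take $\phi=v_k$ in \eqref{weakk} and multiply by $\gamma$. The right-hand side is $\equiv0$, after one integration by parts in time for $j=0$. On the left, $\gamma\int v_{k+2}\cdot v_k\equiv-\gamma\int|v|^2$. As before $\gamma[k,k-l,l]\equiv0$ for $1\le l\le k-1$, and the same holds for $l=k$ by \eqref{bell}. Therefore $\gamma\int|v|^2\equiv\sigma\gamma\int_\Gamma\theta_k^2\equiv\gamma E_k$, and \eqref{goal} follows.
\end{proof}

\begin{corollary}\label{cor}
Let $k\ge20$. There exist $c,C>0$ such that the following holds.
\begin{itemize}
\item[(a)] If $\|\eta\|_{C^3}+W_{20}\le c$ on a bounded interval $I\ni t_0$, then
$$\sup_IW_k\le C(1+|I|+W_k(t_0))^C,$$
and the solution extends smoothly beyond $I$.
\item[(b)] If $\|\eta(t_0)\|_{C^3}+W_k(t_0)\le\epsilon\le c$, then the solution exists and satisfies $\|\eta\|_{C^3}+W_k\le C\epsilon$ for $|t-t_0|\le c/\epsilon$.
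\end{itemize}
\end{corollary}

\begin{proof}
We have $M_k\le W_{k-1}$ and $W_k^2\le C(M_k^2+E_k)$. So the bound in (a) follows from Proposition \ref{energy}, by Young's inequality and induction on $k$.

For the extension, decrease $c$ so that this bound and \eqref{ell1} hold up to a large fixed index $J$. By \eqref{ell3} the velocity is log-Lipschitz. Hence $\omega$ is bounded in $C^a$ on $I$, for some $a\in(0,\frac14)$. Assume that $\omega$ and the $\theta_j$, $j\le J$, are bounded in $C^{n+a}$, and that $\eta$ is bounded in $C^{n+2+a}$. This holds for $n=0$. Schauder's estimate for the system \eqref{div}, \eqref{curl}, \eqref{bdy} then bounds $v_j$ in $C^{n+1+a}$ and $m_j$ in $C^{n+a}$, successively for $j=1,\dots,J$. By transport, $\omega$ is bounded in $C^{n+1+a}$. By \eqref{dq} and \eqref{bdy}, so are $\kappa_j$ and $\theta_j$ for $j\le J-2$. The assumption therefore holds with $(n+1,J-2)$. After $s_0$ steps Lemma \ref{persist} applies.

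For (b), as long as $\|\eta\|_{C^3}+W_k\le C_1\epsilon$, Proposition \ref{energy} gives
$$E_k\le C\epsilon^2+C(1+|t-t_0|)C_1^3\epsilon^3.$$
The conservation laws give $M_1\le C\epsilon$. The $v_j$ are the successive time derivatives of the curve $t\mapsto X(t)\in L^2$. So the intermediate ones are bounded by the Landau--Kolmogorov inequality, or by Taylor's formula if $|t-t_0|\le1$. With \eqref{ell2}, this improves the assumed bound if $C_1$ is large and $c$ is small. Existence follows from (a).
\end{proof}

\section{Normal form along the trajectories}\label{secNF}

We now assume that the frequencies are non resonant. Fix an integer $b\ge3$. Let $\delta>0$ be small in terms of $b$, let $\eps$ be small in terms of all other parameters, and set
$$N=\lfloor\eps^{-\delta}\rfloor,\qquad\Lambda=N^{\nu(2b+2)+2},\qquad\mu=4b\lambda_N,\qquad\Theta=\eps^{-1/20},\qquad\varrho=\eps^{9/10}.$$
We consider a solution which satisfies, on a bounded interval $I$,
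\begin{equation}\label{hyp}
\|\eta\|_{C^3}+W_{40}\le C\eps^{19/20}.
\end{equation}

The low and the high frequencies are
$$F_0=\{0,\pm\lambda_1,\dots,\pm\lambda_N\},\qquad F_+=\{\lambda_n:\ n>N\}\cup[\mu,\infty).$$
Let $\Sigma_0=F_0+\dots+F_0$, with $b$ terms, and $\Sigma_+=F_++\Sigma_0$. Then
\begin{equation}\label{gap}
\operatorname{dist}\big(\Sigma_+,\ \Sigma_0\cup(-\Sigma_+)\big)\ge10b/\Lambda .
\end{equation}
Indeed, a difference involving a point of $[\mu,\infty)$ is at least $\mu-2b\lambda_N$. Any other difference is a combination of at most $2b+2$ frequencies of index $O(N)$, in which some $\lambda_n$ with $n>N$ has a positive coefficient. In the same way, each point of $\Sigma_0$ has a unique expression $\sum_{n\le N}c_n\lambda_n$ with $\sum|c_n|\le b$, and these points are $10b/\Lambda$ apart.

We identify a function of $\tau\in\R$ with the Fourier multiplier in time which it defines. The \emph{spectrum} of a function of time is the support of its Fourier transform. By mollifying indicator functions at the scale $1/\Lambda$, we choose the following multipliers.
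\begin{itemize}
\item $\pi_0$ (even) and $\pi_+$ equal $1$ within $1/(2\Lambda)$ of $F_0$ and of $F_+$ respectively, and vanish at distance $1/\Lambda$ from these sets. We put $\pi_-(\tau)=\pi_+(-\tau)$ and $\pi_*=1-\pi_0-\pi_+-\pi_-$.
\item $\Pi$ equals $1$ within $b/\Lambda$ of $\Sigma_+$, and vanishes at distance $2b/\Lambda$.
\item For $1\le n\le N$, $\Pi_n$ is odd, equals $c_n$ within $b/\Lambda$ of $\sum c_j\lambda_j\in\Sigma_0$, and vanishes at distance $2b/\Lambda$ from $\Sigma_0$.
\end{itemize}
Let $\chi$ be an even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-\frac32,\frac32]$. Let $\chi_I$ be a cutoff supported in $I$ and equal to $1$ except within distance $1$ of its ends. We define, particle by particle,
$$X_+=\frac{\Pi}{i\tau}(\chi_I\dot X),\qquad\Ac(t)=\operatorname{Im}\int\overline{X_+}\cdot\dot X_+,\qquad\fa(t)=\|X_+\|_{L^2((t-1,t+1);L^2)}.$$
The functions $\Ac$ and $\fa$ do not depend on the choice of area preserving labels.

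All the multipliers $m$ that we use satisfy $|\partial_\tau^jm|\le C_j\Lambda^{C+2j}\langle\tau\rangle^{-j}$. Hence they have norm $O(\Lambda^C)$ on $C^a(\R;Y)$, for any Banach space $Y$ and non integer $a>0$. For small $\delta$, their kernels and all the derivatives of these kernels are $O(\eps^\infty)$ in $L^1(\{|t|\ge c\Theta\})$, for any $c>0$. Here and below, the exponent in $\Lambda^C$ depends only on $b$. So $\Lambda^C$ is an arbitrarily small power of $1/\eps$ when $\delta$ is small. In particular \eqref{hyp} gives
\begin{equation}\label{apriori}
\sup\fa+\|X_+\|_{C^{40}(\R;L^2)}\le\varrho .
\end{equation}

\begin{theorem}\label{NF}
Let $t_0\in I$ be at distance at least $3\Theta$ from the ends of $I$, and let $\fa_*=\sup_{|t-t_0|\le\Theta}\fa(t)$. Then
\begin{gather}
|\dot\Ac(t_0)|\le\fa_*^{5/2}+\varrho^b,\label{A1}\\
\fa(t_0)^2\le C\Theta\sup_{|t-t_0|\le\Theta}|\Ac(t)|+\varrho\,\fa_*^2+\varrho^b.\label{A2}
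\end{gather}
If moreover $M_{j+4}\le1$ for $|t-t_0|\le2\Theta$, then
\begin{equation}\label{A3}
|\Ac(t_0)|\le C_j\eps^{-1}N^{-3j}+\varrho^b.
\end{equation}
Finally, there are functions $\Jc_n$, $1\le n\le N$, independent of $t_0$, such that
\begin{equation}\label{A4}
|\Jc_n(t_0)-I_n(t_0)|\le\eps^{13/5},\qquad|\dot\Jc_n(t_0)|\le\fa_*^{1/2}+\varrho^b.
\end{equation}
\end{theorem}

\begin{proof}
We use the labels of Section \ref{secLag} at time $t_0$.

\step{Localization}
By Lemma \ref{ell} and the preservation of area, the function
$$\mathsf F=\int_{|t-t_0|\le2\Theta}|\nabla u|(t,X(t,\cdot))\,dt$$
satisfies $\|\mathsf F\|_{L^p}\le Cp\varrho$ for all $p\ge2$. Gronwall's lemma gives $|\nabla\xi|\le C(\varrho+e^{\mathsf F}-1)$. Expanding the exponential, we get $\|\xi\|_{W^{1,p}}\le C_p\varrho$ for $|t-t_0|\le2\Theta$, when $\eps$ is small in terms of $p$. By Lemma \ref{ell}, the chain rule, and the first and fifth equations of \eqref{flat}, $Z$ is $O(\varrho)$ in $C^2_tY_p$ on this interval.

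From now on $Z$ is multiplied by $\chi((t-t_0)/\Theta)$. It is then defined on $\R$, and it solves \eqref{flat} for $|t-t_0|\le\Theta$.

We write $f=\Oc(e)$ if, for all $p$ and all $\vartheta<1$, the norm of $f$ in $C^{3/2}(\R;Y_p)$ is at most a power of $1/\eps$, and
$$\|f\|_{C^{3/2}(\{|t-t_0|\le\vartheta\Theta\};Y_p)}\le C_{p,\vartheta}\Lambda^Ce+O(\eps^\infty).$$
We use the same notation with other target spaces. It is stable under our multipliers and compatible with products. Only finitely many $p$ and $\vartheta$ will be needed. We have $Z=\Oc(\varrho)$. For $|t-t_0|\le\vartheta\Theta$, the function $X_+-\Pi\xi$ and its time derivatives are $O(\eps^\infty)$ in $L^2$.

\step{Expansion of the solution}
Set
$$Z^0=\pi_0Z,\qquad Z^\pm=\big(\Rc(-\pi_\pm\alpha,0,\dots,0),\ \pi_\pm\alpha\big).$$
Let $m$ be a multiplier vanishing near $\tau=0$. It eliminates $\omega$ and $c_0$ from \eqref{flat}. So, up to $O(\eps^\infty)$,
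\begin{equation}\label{mZ}
m(\xi,q,w)=\Rc(-m\alpha,0,\dots,0)+m\,\Rc\big(\Nc_1,\Nc_2,(i\tau)^{-1}\Nc_3,\Nc_4,\Nc_5,0\big).
\end{equation}
The factor $(i\tau)^{-1}$ restores the time derivative lost in $\Nc_3$. By Lemma \ref{inverse}, the first component of \eqref{mZ} expresses $(1-\tau^2K)m\xi$ in terms of $\Nc$. On the support of $\pi_*$ we have $|\tau|\le\mu$, and $1-\tau^2K$ has an inverse of norm $O(\Lambda^C)$ on $L^2$. Thus $\pi_*\alpha=-\tau^2\pi_*\xi$ is an operator valued multiplier applied to $\Nc$. We insert this in \eqref{mZ} with $m=1-\pi_0$ and obtain
$$Z=Z^0+Z^++Z^-+\mathcal M(Z)+O(\eps^\infty).$$
Here $\mathcal M$ is a series of multilinear maps of degree at least two. Each of them multiplies the bounds $\Oc(\cdot)$ of its arguments and adds their spectra. Substituting the equation into itself $b$ times gives
$$Z=\Pc(Z^0+Z^++Z^-)+\Oc(\varrho^{b+1}),$$
where $\Pc$ is the identity plus a finite sum of such maps, of degrees $2$ to $b$.

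Let $\fh\le\varrho$ be any number such that $\pi_+\alpha=\Oc(\fh)$, and let $e=\fh^2+\varrho^{b+1}$. Then $Z^\pm=\Oc(\fh)$, and
\begin{equation}\label{exp}
Z=\Pc(Z^0)+d\Pc(Z^0)Z^++d\Pc(Z^0)Z^-+\Oc(e).
\end{equation}
The spectra of the three terms lie within $b/\Lambda$ of $\Sigma_0$, $\Sigma_+$ and $-\Sigma_+$. By \eqref{gap},
\begin{equation}\label{PiZ}
\Pi Z=d\Pc(Z^0)Z^++\Oc(e)=\Oc(\fh+e).
\end{equation}
Up to $O(\eps^\infty)$ we have $\pi_+\alpha=\pi_+\partial_t^2X_+$. On intervals of length two, $H^4\subset C^{7/2}$, and $H^4$ interpolates between $L^2$ and $H^{40}$. By \eqref{apriori} we may therefore take
\begin{equation}\label{hchoice}
\fh=\min(\varrho,\fa_*^{9/10}).
\end{equation}

\step{The chain rule}
Let $\Ec$ be a convergent series of bounded multilinear maps from some $Y_p$ to a Banach space. We claim that
\begin{equation}\label{chain}
\Pi\,\Ec(Z)=d\Ec(Z)\,\Pi Z+\Oc(e),\qquad\Pi_n\Ec(Z)=d\Ec(Z)\,\Pi_nZ+\Oc(\fh+e).
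\end{equation}
Let $\mathcal Q$ be the truncation of $\Ec\circ\Pc$ at degree $b$. The argument which gave \eqref{PiZ} shows that
$$\Pi\,\Ec(Z)=d\mathcal Q(Z^0)Z^++\Oc(e)=d\Ec(\Pc(Z^0))\,d\Pc(Z^0)Z^++\Oc(e).$$
The first formula now follows from \eqref{exp} and \eqref{PiZ}. For the second one, split $Z^0$ into its parts near the points of $F_0$. By definition $\Pi_n$ obeys the Leibniz rule on multilinear expressions of degree at most $b$ in these parts. So $\Pi_n\mathcal Q(Z^0)=d\mathcal Q(Z^0)\Pi_nZ^0$, and likewise for $\Pc$. This proves the second formula. The same proof applies to $\Ec=\int|\dot\xi|^2$.

\step{Conservation of the action}
Write $\Pi Z=(\xi_+,q_+,w_+,\alpha_+)$, and set $P_+=q_+-g\xi^2_+$ and $\theta_+=w_+/\cos\theta$. We apply \eqref{chain} to the relations $\det\nabla_aX=1$ and $\nn\cdot\partial_1X=0$, and to \eqref{weak} regarded as an equation in the dual of $W^{1,20}$. At time $t_0$ this gives
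\begin{gather*}
\{X,\xi_+\}=\Oc(e)\ \text{ in }L^{20},\qquad\nn\cdot\xi_+'=\theta_++\Oc(e)\ \text{ in }H^{-1/4},\\
\int\alpha_+\cdot\phi+\sigma\int_\Gamma\theta_+\,\nn\cdot\phi'=B(P_+,X,\phi)+B(P,\xi_+,\phi)+\Oc(e)\|\phi\|_{W^{1,20}}.
\end{gather*}
We choose $\phi=\overline{\xi_+}$ and obtain
$$\int\alpha_+\cdot\overline{\xi_+}=-\sigma\int_\Gamma|\theta_+|^2+B(P,\xi_+,\overline{\xi_+})+\Oc\big(e(\fh+e)\big).$$
Both explicit terms on the right are real. The imaginary part of the left-hand side is $\dot\Ac(t_0)+O(\eps^\infty)$. With \eqref{hchoice} we get $|\dot\Ac(t_0)|\le\Lambda^C(\fa_*^{27/10}+\varrho^{b+1})$. As $\fa_*\le\varrho$, this proves \eqref{A1}.

Under the assumption of \eqref{A3}, write $\pi_+\alpha=\pi_+(i\tau)^{-j}\partial_t^j\alpha$. This shows that we may also take $\fh=\min(\varrho,C_j\lambda_N^{-j})$. Then \eqref{A3} follows from \eqref{PiZ}.

\step{Coercivity}
We return to the choice \eqref{hchoice}. Let $\pi_<$ equal $1$ for $\tau\le2$ and $0$ for $\tau\ge3$. Split $Z^+=Z^\flat+Z^\sharp$, with $Z^\flat=\chi(\tau/\mu)Z^+$. Up to $O(\eps^\infty)$, $Z^\flat$ is the image of $X_+$ by a compactly supported multiplier. Hence $Z^\flat=\Oc(\fa_*)$, without the loss in \eqref{hchoice}. The spectra of $Z^\flat$ and of $d\Pc(Z^0)Z^\sharp$ lie in $\{\tau>3\}$, because $\mu=4b\lambda_N$. So \eqref{PiZ} gives
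$$\pi_<\Pi Z=\pi_<\big(d\Pc(Z^0)-1\big)Z^\flat+\Oc(e)=\Oc(\varrho\fa_*+e).$$

Let $\rho(t)=\chi(4(t-t_0)/\Theta)$, $f=\rho\,(1-\pi_<)\Pi\xi$ and $\tilde f=\rho\,\pi_<\Pi\xi$. Up to $O(\eps^\infty)$, the spectrum of $f$ lies in $\{\tau\ge1\}$. Since $\rho$ is real, Plancherel's formula in $L^2(\R;L^2)$ gives, up to $O(\eps^\infty)$,
$$\int\rho^2\Ac\,dt=\operatorname{Im}\big\langle\partial_t(f+\tilde f),f+\tilde f\big\rangle\ge\|f\|^2-2\|f\|\,\|\tilde f\|_{H^1_t}-\|\tilde f\|_{H^1_t}^2 .$$
It follows that
$$\fa(t_0)^2\le C\Theta\sup_{|t-t_0|\le\Theta}|\Ac|+\Theta\Lambda^C(\varrho\fa_*+e)^2.$$
This implies \eqref{A2}, because $\fh^2\le\varrho^{4/5}\fa_*$.

\step{The low harmonics}
Let $\langle\cdot\rangle$ denote the multiplier $\chi(\Lambda\tau/2)$. We define
$$\psi=\frac{\Pi_n}\tau(\chi_I\dot X),\qquad\mathsf J=\Big\langle\chi_I\int\dot X\cdot\psi\Big\rangle,\qquad\Jc_n=\frac{\lambda_n\,n\tanh(hn)}{2\pi}\,\mathsf J .$$
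Near $t_0$ we have $\psi=i\Pi_n\xi+O(\eps^\infty)$. By \eqref{chain} applied to $\det\nabla_aX=1$, we have $B(P,X,\psi)=\Oc(\fh+e)$. The variation of $\tg$ is orthogonal to $dX$. So \eqref{weak} and \eqref{chain} give
\begin{align*}
\frac d{dt}\int\dot X\cdot\psi&=\int\dot X\cdot\dot\psi-g\int e_2\cdot\psi-\sigma\int_\Gamma\tg\cdot d\psi+B(P,X,\psi)\\
&=i\Pi_n\Big(\frac12\int|\dot\xi|^2-g\int e_2\cdot\xi-\sigma\int_\Gamma\tg\cdot dX\Big)+O\big(\Lambda^C(\fh+e)\big).
\end{align*}
Since $\Pi_n$ vanishes on the support of $\langle\cdot\rangle$, the second bound in \eqref{A4} follows.

It remains to identify $\mathsf J$. Let $\xi_{(n)}$ be the part of $\pi_0\xi$ with spectrum near $\lambda_n$. By \eqref{gap}, $\Pi_nZ^\pm=0$. So \eqref{exp} gives $\psi=i(\xi_{(n)}-\overline{\xi_{(n)}})+\Oc(\varrho^2)$, and then
$$\mathsf J=2\operatorname{Im}\int\overline{\xi_{(n)}}\cdot\dot\xi_{(n)}+\Oc(\varrho^3).$$
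By \eqref{mZ}, \eqref{flat} and Lemma \ref{inverse}, both $(1-\tau^2K)\xi_{(n)}$ and $(\partial_t^2+\lambda_n^2)Q_n\xi$ are $\Oc(\varrho^2)$. Dividing by the symbols where they are invertible, we get
$$\dot\xi_{(n)}=i\lambda_n\xi_{(n)}+\Oc(\varrho^2),\qquad Q_n\xi=\xi_{(n)}+\overline{\xi_{(n)}}+\Oc(\varrho^2).$$
Hence $2\lambda_n\mathsf J=\|Q_n\dot\xi\|^2+\lambda_n^2\|Q_n\xi\|^2+\Oc(\varrho^3)$. At time $t_0$, an integration by parts gives
$$\langle\xi,\nabla\varphi_{\pm n}\rangle=2\pi\hat\eta(\pm n)+O(N\varrho^2),\qquad\langle\dot\xi,\nabla\varphi_{\pm n}\rangle=2\pi\partial_t\hat\eta(\pm n)+O(N\varrho^2).$$
Thus $|\Jc_n(t_0)-I_n(t_0)|\le\Lambda^C\varrho^3\le\eps^{13/5}$.
\end{proof}

\section{Proof of the main Theorem}

Let $C_0\ge1$ be an integer larger than the exponent of Corollary \ref{cor}(a) for $k=44$. It does not depend on $r$. We choose, in this order,
$$R=44(C_0r+4),\qquad b=4R,\qquad\delta\text{ small in terms of }b,\qquad\text{an integer }j\ge R/\delta .$$
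Then we take $s$ so large that $W_k(0)\le C\eps$ for all $k\le j+4$. This is possible for the following reason. By \eqref{div}, \eqref{dq} and \eqref{bdy}, $q_i$ solves a Poisson problem whose data are differential expressions in $\eta,v_1,\dots,v_{i+1}$ vanishing at the rest state, and \eqref{dq} then gives $v_{i+2}$. Each step costs finitely many derivatives.

Let $T^*$ be the largest $T\le\eps^{-r}$ such that the solution exists on $[-T,T]$ and satisfies there
\begin{equation}\label{boot}
\|\eta\|_{C^3}+W_{40}\le\eps^{19/20}.
\end{equation}
By Corollary \ref{cor}(b), the solution extends to $I=\{|t|\le T^*+\eps^{-1/2}\}$ and satisfies \eqref{hyp} there. By Corollary \ref{cor}(a), $W_{44}\le\eps^{-C_0r}$ on $I$. Hence
\begin{equation}\label{poly}
\|X_+\|_{C^{44}(\R;L^2)}\le\eps^{-C_0r-1}.
\end{equation}

\step{Control of the high frequencies}
By Corollary \ref{cor}(b), $M_{j+4}\le C\eps$ for $|t|\le2\Theta$. So \eqref{A3} gives $|\Ac(0)|\le\eps^{2R}/4$. Let $T_1$ be the largest $T\le T^*$ such that $|\Ac|\le\eps^{2R}$ on $[-T,T]$, and let $H(T)=\sup_{|t|\le T}\fa(t)$. By \eqref{apriori}, $H\le\varrho$.

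Our multipliers are not causal, so we have to look slightly beyond $T_1$. For $T_1\le T\le T_1+20R\Theta$, \eqref{A1} gives
$$\sup_{|t|\le T+\Theta}|\Ac|\le\eps^{2R}+C\Theta\big(H(T+2\Theta)^{5/2}+\varrho^b\big).$$
We insert this in \eqref{A2}. As $\Theta^2\varrho^{1/2}=\eps^{7/20}$, we get
$$H(T)^2\le C\Theta\eps^{2R}+\eps^{1/4}H(T+2\Theta)^2 .$$
After $8R$ iterations,
\begin{equation}\label{tiny}
H(T_1+\Theta)\le\eps^{R-1}.
\end{equation}
Using \eqref{A1} again, we find for $|t|\le T_1$
$$|\Ac(t)|\le\tfrac14\eps^{2R}+\eps^{-r}\big(\eps^{5(R-1)/2}+\varrho^b\big)\le\tfrac12\eps^{2R}.$$
By continuity, $T_1=T^*$.

\step{Control of the material derivatives}
We interpolate between \eqref{tiny} and \eqref{poly}, using $H^{43}\subset C^{42}$ on intervals of length two. For $i\le42$ and $|t|\le T^*+\Theta$ this gives
$$\|\partial_t^iX_+(t)\|_{L^2}\le C\eps^{(R-1)/44-C_0r-1}\le\eps^2 .$$
For $|\tau|\ge\mu$ we have $\Pi(\tau)+\Pi(-\tau)=1$. Therefore
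$$\chi_I\dot X=\chi(\tau/\mu)(\chi_I\dot X)+\big(1-\chi(\tau/\mu)\big)\partial_t\big(X_++\overline{X_+}\big).$$
By conservation of energy, $\|\dot X\|_{L^2}\le C\eps$. We conclude that
\begin{equation}\label{final}
M_i(t)\le C\mu^{i-1}\eps\qquad\text{for }i\le42,\quad|t|\le T^*.
\end{equation}
By Lemma \ref{ell}, $\|\eta\|_{C^3}+W_{40}\le C\mu^{41}\eps$ on $[-T^*,T^*]$. Since $\mu\le C\eps^{-3\delta/2}$, this improves \eqref{boot} when $\delta$ is small. Hence $T^*=\eps^{-r}$, and the solution is smooth on $[-\eps^{-r},\eps^{-r}]$.

\step{Control of the low harmonics}
By \eqref{A4} and \eqref{tiny}, for $n\le N$ and $|t|\le\eps^{-r}$,
$$|I_n(t)-I_n(0)|\le2\eps^{13/5}+\eps^{-r}\big(\eps^{(R-1)/2}+\varrho^b\big)\le\eps^{5/2}.$$
This is \eqref{actions}.

To obtain \eqref{bound}, we increase $s$ so that the whole argument also applies with $\delta/20$ in place of $\delta$. Then \eqref{final} gives $M_4\le C\eps^{1-\delta/4}$. We split $\eta$ smoothly at the spatial frequency $N=\lfloor\eps^{-\delta}\rfloor$, and we use \eqref{actions} for the low part and \eqref{ell2} for the high part:
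$$\|\eta\|_{C^3}+\|\partial_t\eta\|_{C^{5/4}}\le C\sum_{n\le N}n^3\big(I_n(0)^{1/2}+\eps^{5/4}\big)+CN^{-1/4}M_4\le C\eps .$$
Together with \eqref{ell3}, this gives \eqref{bound}. The proof of Theorem \ref{main} is complete. \qed

\end{document}
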